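\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\T}{\mathbb T}
\newcommand{\be}{\boldsymbol e}
\newcommand{\bn}{\mathbf n}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Vortices with spinning V-state cores]{Existence of co-rotating and travelling vortices with spinning V-state cores for the Euler equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a Newton scheme for contour dynamics, we prove that every nondegenerate rotating vortex patch, whatever its shape and topology, is the limiting core of a desingularization of point vortices for the planar Euler equation. The solutions are co-rotating polygons or travelling pairs. They are periodic in time in the moving frame, and their cores spin rapidly and do not become radial as their size tends to zero. The result covers all Kirchhoff ellipses and all patches on the global bifurcation curves issuing from the disk. In general the core is surrounded by a halo of vanishing strength and circulation. On the global $m$-fold curves with $m\ge3$ no halo is needed.
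\end{abstract}

\maketitle

\section{Introduction}

We study the vorticity form of the planar Euler equation,
\begin{equation}\label{1-1}
\partial_t\theta+\mathbf u\cdot\nabla\theta=0,\qquad \mathbf u=J\nabla\psi_\theta,\qquad \psi_\theta=\frac1{2\pi}\log|\cdot|*\theta .
\end{equation}
Here $J=Q_{\pi/2}$, and $Q_\beta$ is the counterclockwise rotation by the angle $\beta$. Data in $L^1\cap L^\infty$ generate a unique global solution \cite{Yud}, but few solutions can be described for all time. Two classes have received particular attention.

The first consists of the V-states, that is, the patches $\chi_D$ which rotate rigidly. Besides Kirchhoff's ellipses, there is for each $m\ge3$ a branch of $m$-fold symmetric V-states bifurcating from the disk \cite{Bur,HMV}. Hassainia, Masmoudi and Wheeler \cite{HMW} continued it to a global curve $\mathscr C_m$. V-states with one hole were found in \cite{dlH}, and with several holes in \cite{BCG,XZ}.

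The second class consists of concentrated solutions which desingularize point vortices. Co-rotating and travelling patches of this kind were obtained variationally by Turkington \cite{Tur} and through contour dynamics by Hmidi and Mateu \cite{HM}; see \cite{Gar,HW} for other configurations. After rescaling, each core converges to a disk. Cao, Qin, Zhan and Zou \cite{CQZZ} looked for cores of a different kind, and constructed solutions whose cores are bounded by two nearly concentric circles. These cores are still radial in the limit. For rigid motions this is forced: a limiting core is a stationary solution, and smooth stationary patches of one sign are radial by G\'omez-Serrano, Park, Shi and Yao \cite{GPSY}.

A non-radial core of one sign should therefore spin. This is the picture behind Kida's ellipse in a linear flow \cite{Kida} and the moment model of Melander, Zabusky and Styczek \cite{MZS}. For the full equation it leads to small divisors, because a spinning core is periodically forced by its neighbours. KAM methods have produced quasi-periodic patches near a single ellipse \cite{BHM}, and leapfrogging patches with nearly circular cores \cite{HHM}. The work closest to ours is by Franzoi, Hmidi and Montalto \cite{FHM}. They ask how the $m$-fold branches react to the strain of a distant vortex, and construct time-periodic solutions near a steady travelling pair. Their cores are small perturbations of disks, with an amplitude much smaller than the ratio of size to distance. To our knowledge, no desingularization has been constructed whose cores stay close to a given non-radial V-state for all time.

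We show that the first class of solutions supplies cores for the second. We call a non-radial V-state \emph{nondegenerate} if
\begin{itemize}
\item it is bounded by finitely many disjoint analytic Jordan curves, on which the velocity in the rotating frame does not vanish;
\item the infinitesimal rotation spans the solutions of the linearized V-state equation, at fixed angular velocity, that preserve the area enclosed by each curve.
\end{itemize}
No symmetry, smallness or stability is assumed. A related notion appears in \cite{RS}.

We seek co-rotating solutions of the form
\begin{equation}\label{1-2}
\theta_\ep(x,t)=\frac1{\ep^2}\sum_{\nu=0}^{N-1}\vartheta_\ep\Big(\frac{Q_{-\Omega_\ep t-2\pi\nu/N}\,x-\be_1}{\ep},\frac t{\ep^2}\Big),
\end{equation}
where $\be_1,\be_2$ is the standard basis and
\begin{equation}\label{1-3}
\vartheta_\ep(\cdot,\tau)=\chi_{D_\ep(\tau)}+\delta_\ep\chi_{B_\ep(\tau)},\qquad \overline{D_\ep(\tau)}\subset B_\ep(\tau).
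\end{equation}
We call the second term the halo.

\begin{theorem}\label{thm1}
Let $N\ge2$, and let $D$ be a nondegenerate V-state with angular velocity $\omega_0$. For every sufficiently small $\ep>0$, equation \eqref{1-1} has a global solution \eqref{1-2}--\eqref{1-3} in which $D_\ep(\tau)$ and $B_\ep(\tau)$ have analytic boundaries and are $2\pi/\omega_\ep$-periodic in $\tau$. As $\ep\to0$,
\begin{equation}\label{1-4}
\omega_\ep\to\omega_0,\qquad Q_{-\omega_\ep\tau}\,\partial D_\ep(\tau)\to\partial D\ \text{ in $C^2$, uniformly for }\tau\in\mathbb R,
\end{equation}
\begin{equation}\label{1-5}
0<\delta_\ep\to0,\qquad \delta_\ep|B_\ep|\to0,\qquad \ep\sup_\tau\operatorname{diam}B_\ep(\tau)\to0,
\end{equation}
and $\Omega_\ep\to(N-1)|D|/(4\pi)$. In particular, $\theta_\ep(\cdot,0)$ converges in the sense of measures to $N$ point vortices of circulation $|D|$ at the vertices of a regular polygon.

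The same conclusion holds for every Kirchhoff ellipse and for every non-circular patch on $\mathscr C_m$, $m\ge3$, degenerate or not.
\end{theorem}

Nondegenerate V-states with holes are exhibited in Remark \ref{rem-holes}. On the global curves we obtain genuine patch solutions.

\begin{theorem}\label{thm2}
Let $N\ge2$ and $m\ge3$, and let $D$ be any non-circular patch on $\mathscr C_m$. Then the conclusion of Theorem \ref{thm1} holds with no halo, that is, with $\vartheta_\ep(\cdot,\tau)=\chi_{D_\ep(\tau)}$.
\end{theorem}

For travelling pairs we write $x^*=(-x_1,x_2)$ and use the ansatz
\begin{equation}\label{1-6}
\theta_\ep(x,t)=\frac1{\ep^2}\Big[\vartheta_\ep\Big(\frac{x-W_\ep t\be_2-\be_1}\ep,\frac t{\ep^2}\Big)-\vartheta_\ep\Big(\frac{x^*-W_\ep t\be_2-\be_1}\ep,\frac t{\ep^2}\Big)\Big].
\end{equation}

\begin{theorem}\label{thm3}
Theorems \ref{thm1} and \ref{thm2} hold with \eqref{1-6} in place of \eqref{1-2}. The speed satisfies $W_\ep\to-|D|/(4\pi)$, and $\theta_\ep(\cdot,0)$ converges to two point vortices of circulations $\pm|D|$ at $\pm\be_1$.
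\end{theorem}

\begin{remark}
No small value of $\ep$ is excluded: resonances are avoided by adjusting the core slightly. We do not treat cores spinning with independent phases, and we do not know whether the halo can always be removed.
\end{remark}

The proof has three ingredients. First, we parameterize each contour so that fluid particles travel along it at a constant rate. The linearized operator for the normal displacement is then a Fourier multiplier plus an operator with analytic kernel, however far the contours are from circles. This adapts the parameterization method of KAM theory \cite{LGJV}, and it reduces the small divisor problem to a Fredholm alternative. Second, the obstructions due to translation and rotation are removed by modifying terms in the spirit of Moser \cite{Mos}; the artificial ones vanish by conservation of energy and impulse. Third, the spectrum of a general V-state is unknown and may resonate with its spin. The halo changes the spin while leaving the shape and the spectrum almost unchanged, and so destroys these resonances. On $\mathscr C_m$ we instead exclude them by a computation at the disk and analytic continuation.

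Section 2 contains the contour equation and its linearization. In Section 3 we construct co-rotating solutions from a family of nonresonant cores. In Section 4 we produce such families and prove Theorems \ref{thm1} and \ref{thm2}. Section 5 treats travelling pairs.

\section{The contour equation and function spaces}

\subsection{The equation}
For $\vartheta$ supported in a fixed ball and $\ep$ small, \eqref{1-2} solves \eqref{1-1} provided that
\begin{equation}\label{2-1}
\partial_\tau\vartheta+J\nabla\Phi\cdot\nabla\vartheta=0,\qquad
\Phi[\vartheta](y)=\psi_\vartheta(y)+\int E(\ep y,\ep y')\vartheta(y')\,dy'-\mu_1P(y),
\end{equation}
where $\mu_1=\ep\Omega_\ep$ and
\[
E(a,b)=\frac1{2\pi}\sum_{\nu=1}^{N-1}\log\big|\be_1+a-Q_{2\pi\nu/N}(\be_1+b)\big|,\qquad P(y)=y_1+\frac\ep2|y|^2.
\]
The kernel $E$ is symmetric and analytic near $(0,0)$. Moreover, with $w_*=(N-1)/(4\pi)$,
\begin{equation}\label{2-2}
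\nabla_aE(0,0)=w_*\be_1,\qquad \int\nabla P\cdot J\nabla\Phi[\vartheta]\;\vartheta\,dy=0 .
\end{equation}
The second identity holds because the flow of $J\nabla P$, a rotation about $-\be_1/\ep$, preserves the symmetric kernel $\frac1{2\pi}\log|y-y'|+E(\ep y,\ep y')$.

Let $\T=\mathbb R/2\pi\mathbb Z$. If $z=(z_1,\dots,z_n)$ parameterizes disjoint, positively oriented Jordan curves with interiors $D_k$, and $\kappa\in\mathbb R^n$, we put $\theta_z=\sum_k\kappa_k\chi_{D_k}$. Multiplying the vorticity by a constant rescales time, so we may normalize the spin of the core to $1$. We take $z=z(\phi,\sigma)$ on $\T^2$ and set
\begin{gather*}
\vartheta(\cdot,\phi)=\theta_{z(\phi,\cdot)}\circ Q_{-\phi},\\
\Psi(\phi,x)=\Phi[\vartheta(\cdot,\phi)](Q_\phi x)-\tfrac12|x|^2+\mu_2\,\be_2\cdot Q_\phi x+\mu_3H(x).
\end{gather*}
The terms with $\mu_2,\mu_3$ are artificial, and $H$ is a real polynomial chosen below. The equation for $v=(z,c,\mu)$, with $c\in\mathbb R^n$ and $\mu\in\mathbb R^3$, is
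\begin{equation}\label{2-3}
F_k(v):=\mathcal D z_k-J\nabla\Psi(\phi,z_k)=0,\qquad k=1,\dots,n,
\end{equation}
where $\mathcal D$ acts on the $k$-th component as $\partial_\phi+c_k\partial_\sigma$. It says that the curves $\tau\mapsto Q_\tau z_k(\tau,\sigma+c_k\tau)$ are trajectories of
\begin{equation}\label{2-4}
J\nabla(\Phi+\widetilde H),\qquad \widetilde H(y,\tau)=\mu_2y_2+\mu_3H(Q_{-\tau}y).
\end{equation}
Thus a solution of \eqref{2-3} with $\mu_2=\mu_3=0$ gives a $2\pi$-periodic weak solution of \eqref{2-1}.

Write $a\wedge b=a_1b_2-a_2b_1$. Operations on $n$-tuples are componentwise. We define
\[
\bn=-\frac{Jz_\sigma}{z_\sigma\cdot z_\sigma},\qquad Y_a=\partial_\sigma\big[(\partial_{\mu_a}\Psi)(\phi,z)\big]\quad(a=1,2,3),
\]
so that $\bn\wedge z_\sigma=1$. We also put
\[
\Lambda_{kk}=\frac{|z_k(\sigma)-z_k(\sigma')|^2}{4\sin^2\frac{\sigma-\sigma'}2},\qquad \Lambda_{kk'}=|z_k(\sigma)-z_{k'}(\sigma')|^2\quad(k\ne k').
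\]
The stream function generated on the contours by the density $\kappa\eta\,d\sigma$ is
\begin{equation}\label{2-5}
\begin{gathered}
(\mathcal G\eta)_k=-\frac{\kappa_k}2|\partial_\sigma|^{-1}\eta_k+\sum_{k'}\int_\T A_{kk'}(\phi,\sigma,\sigma')\eta_{k'}(\phi,\sigma')\,d\sigma',\\
A_{kk'}=\kappa_{k'}\Big[\frac1{4\pi}\log\Lambda_{kk'}+E\big(\ep Q_\phi z_k(\sigma),\ep Q_\phi z_{k'}(\sigma')\big)\Big].
\end{gathered}
\end{equation}
Here $|\partial_\sigma|^{-1}$ has symbol $1/|j|$ for $j\neq 0$ and annihilates constants.

\subsection{Function spaces}
For functions on $\T^d$ we use the Banach algebra norms
\[
\|f\|_{\rho,s}=\sum_{\ell\in\mathbb Z^d}|\hat f_\ell|\,e^{\rho|\ell|}(1+|\ell|)^s,\qquad \|f\|_\rho=\|f\|_{\rho,0},
\]
where $|\ell|=|\ell_1|+\dots+|\ell_d|$. For $0<t\le\min(\rho,1)$ they satisfy $\|f\|_{\rho-t,s}\le C_st^{-s}\|f\|_\rho$.

Fix $H$, $c_*$, $\kappa_*$ and a regular analytic parameterization $z_*(\sigma)$ of disjoint Jordan curves. Let $\mathcal B_\rho(b)$ be the complex ball
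\[
\|z-z_*\|_{\rho,7}+|c-c_*|+|\mu|+|\kappa-\kappa_*|+|\ep|<b .
\]
For complex $z$, the squares in the formulas above are understood bilinearly.

\begin{lemma}\label{lm2-1}
There are $\rho_0,b_0\in(0,1)$ such that, for $0\le\rho\le\rho_0$, the maps $F$, $\bn$, $Y_a$ and $\partial_\sigma A$ are holomorphic on $\mathcal B_\rho(b_0)$ and bounded in $\|\cdot\|_{\rho,5}$, uniformly in $\rho$. The map $F$ is also holomorphic near $z_*$ from the norm $\|\cdot\|_{\rho,1}$ to the norm $\|\cdot\|_\rho$.
\end{lemma}

\begin{proof}
Let $\Delta f=(f(\sigma)-f(\sigma'))/(e^{i\sigma}-e^{i\sigma'})$. Up to sign, $\Delta e^{ij\sigma}$ is a sum of $|j|$ exponentials of total degree at most $|j|+1$. Hence $\|\Delta f\|_{\rho,s}\le C_s\|f\|_{\rho,s+1}$. Since $\Lambda_{kk}=-e^{i(\sigma+\sigma')}\Delta z_k\cdot\Delta z_k$, each $\Lambda=\Lambda_{kk'}$ is a bounded quadratic function of $z$, with the loss of one derivative.

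Its value $\Lambda_*$ at $z_*$ is positive and analytic. So $\Lambda_*^{-1}$ and $\log\Lambda_*$ have finite norms for small $\rho_0$, and
$\log\Lambda=\log\Lambda_*+\log(1+(\Lambda-\Lambda_*)/\Lambda_*)$
is a convergent power series for small $b_0$. The same argument applies to $\bn$.

The self-induced velocity is
\begin{equation}\label{2-6}
J\nabla\psi_{\theta_z}(z_k)=-\frac1{2\pi}\sum_{k'}\kappa_{k'}\int_\T\log|z_k(\sigma)-z_{k'}(\sigma')|\,\partial_\sigma z_{k'}(\sigma')\,d\sigma'.
\end{equation}
This is $-(\mathcal Gz_\sigma)_k$ with $E$ omitted, so it has the stated properties. The remaining terms are polynomials, convergent power series in $\ep Q_\phi z$, or integrals of such series, because
\[
\int f\theta_z\,dx=\sum_k\kappa_k\int_0^1\!\!\int_\T f(tz_k)\,t\,z_k\wedge\partial_\sigma z_k\,d\sigma\,dt.\qedhere
\]
\end{proof}

By Cauchy's estimates, the first two derivatives of these maps are uniformly bounded on $\mathcal B_\rho(b_0/2)$.

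\subsection{The linearized operator}

\begin{lemma}\label{lm2-2}
Let $\mathcal L=\mathcal D+\partial_\sigma\mathcal G$. Each component of $F\wedge z_\sigma$ has zero mean on $\T^2$, and
\begin{align}
DF(h,0,\lambda)\wedge z_\sigma&=\mathcal L\eta+\lambda\cdot Y+F_\sigma\wedge h,\qquad \eta=h\wedge z_\sigma,\label{2-7}\\
DF(\xi z_\sigma,\hat c,0)&=(\mathcal D\xi+\hat c)z_\sigma+\xi F_\sigma .\label{2-8}
\end{align}
\end{lemma}

\begin{proof}
By holomorphy it suffices to consider real data. We have
\begin{equation}\label{2-9}
F\wedge z_\sigma=z_\phi\wedge z_\sigma+\partial_\sigma[\Psi(\phi,z)].
\end{equation}
The first claim follows, since $\int z_\phi\wedge z_\sigma\,d\sigma=\frac12\partial_\phi\int z\wedge z_\sigma\,d\sigma$.

The function $\eta$ is the outward normal displacement times $|z_\sigma|$, and $\Psi$ is $C^1$ across the contours. Thus, with $U=J\nabla\Psi(\phi,z)$, the variation of $\Psi(\phi,z)$ is $-U\wedge h+\mathcal G\eta+\lambda\cdot\partial_\mu\Psi$. The variation of $z_\phi\wedge z_\sigma$ is $\eta_\phi+\partial_\sigma(z_\phi\wedge h)$. Since $(z_\phi-U)\wedge h=F\wedge h+c\eta$, differentiating \eqref{2-9} gives
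\[
DF(h,0,\lambda)\wedge z_\sigma+F\wedge h_\sigma=\mathcal L\eta+\lambda\cdot Y+\partial_\sigma(F\wedge h),
\]
which is \eqref{2-7}. A reparameterization of the curves does not change $\Psi$. Hence the variation of $U$ in the direction $\xi z_\sigma$ is $\xi U_\sigma$, and \eqref{2-8} follows.
\end{proof}

A \emph{rotating state} is a non-radial $\theta_z$, with $z=z(\sigma)$ analytic and regular, such that
\begin{equation}\label{2-10}
c_kz_k'=J\nabla\big(\psi_{\theta_z}-\tfrac\omega2|x|^2\big)(z_k),
\end{equation}
and such that $\omega$, all $c_k$, all $\kappa_k$ and $\Gamma=\int\theta_z$ are nonzero. A nondegenerate V-state is a rotating state with $\kappa_k=\pm1$. Indeed, the velocity is analytic along each contour by \eqref{2-6}, so we may parameterize the contour proportionally to the travel time, and $\omega\ne0$ by \cite{GPSY}. Dividing $\kappa$, $c$ and $\omega$ by $\omega$ normalizes a state to $\omega=1$.

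At a rotating state, with $\ep=0$, consider
\[
M\eta=\partial_\sigma(c\eta+\mathcal G\eta)
\]
on $n$-tuples of complex functions of $\sigma$ with zero mean. It is $c\partial_\sigma$ plus a bounded operator. Hence it has discrete spectrum, and $M+i\lambda$ is Fredholm of index zero from $\|\cdot\|_{\rho,1}$ to $\|\cdot\|_\rho$. Its eigenfunctions are smooth.

Let $\zeta_k$ be $z_k$ regarded as a complex number. For a normalized state and $\ep=\mu=0$, both $Q_\beta z$ and $z+Q_{-\phi}a$, $a\in\mathbb R^2$, solve \eqref{2-3}. Differentiating and using \eqref{2-7}, we get
\begin{equation}\label{2-11}
M(|z|^2)'=0,\qquad M\zeta'=-i\omega\zeta',\qquad M\bar\zeta'=i\omega\bar\zeta' .
\end{equation}
A state is \emph{nondegenerate} if $\dim\ker M=1$. For V-states this is the definition in Section 1. It is \emph{nonresonant} if
\begin{equation}\label{2-12}
\dim\ker(M+il\omega)=\begin{cases}1,&l=0,\pm1,\\0,&l\in\mathbb Z,\ |l|\ge2.\end{cases}
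\end{equation}

The operator $c+\mathcal G$ is symmetric for the bilinear form $\langle f,g\rangle=\sum_k\kappa_k\int_\T f_kg_k$. If $Mf'=\lambda f'$, then $(c+\mathcal G)f'-\lambda f$ is constant, and so $\langle f,M\eta\rangle=-\lambda\langle f,\eta\rangle$ for $\eta$ of zero mean. Thus $|z|^2$, $\bar\zeta$ and $\zeta$ annihilate the ranges of $M$, $M+i\omega$ and $M-i\omega$ respectively. Stokes' theorem gives
\begin{equation}\label{2-13}
\langle\bar\zeta,\zeta'\rangle=2i\Gamma,\qquad \langle|z|^2,\partial_\sigma H(z)\rangle=2\int Jx\cdot\nabla H\,\theta_z\,dx .
\end{equation}
Since $\theta_z$ is not radial, the compactly supported distribution $Jx\cdot\nabla\theta_z$ is nonzero. Given a reference state, \emph{we choose the polynomial $H$ so that the last integral is nonzero.}

\section{Existence of co-rotating solutions: nonresonant cores}

Let $p\mapsto(z^0(p),c^0(p),\kappa(p))$ be a family of normalized rotating states, with circulations $\Gamma(p)$. Assume that it is real analytic on a compact interval $I$, with $z^0$ taking values in one of the spaces $\|\cdot\|_\rho$, $\rho>0$. We call the family \emph{admissible} if almost every member is nonresonant and no derivative $dc^0_k/dp$ vanishes on $I$.

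\begin{proposition}\label{prop}
For an admissible family there are $C,\rho,\ep_0>0$ with the following property. For each $\ep\in(0,\ep_0)$ and all $p$ in a subset of $I$ of positive measure, equation \eqref{2-3} with $\kappa=\kappa(p)$ has a real solution with $\mu_2=\mu_3=0$ and
\begin{equation}\label{3-1}
\|z-z^0(p)\|_\rho+|c-c^0(p)|+|\mu_1-\ep w_*\Gamma(p)|\le C\ep^2 .
\end{equation}
\end{proposition}

We divide the proof into four lemmas. Put $a_0=\min_{k,I}|dc_k^0/dp|$, and fix an integer $j_0$ with $a_0j_0\ge2\max_{k,I}|d\kappa_k/dp|$. The divisors attached to the mode $e^{i(l\phi+j\sigma)}$ are
\[
d_{klj}=l+c_kj,\qquad \tilde d_{klj}=l+c_kj-\frac{\kappa_k}2\sgn(j)\mathbf 1_{|j|>j_0}.
\]
We say that $(c,\kappa)$ satisfies $DC(\gamma,K)$ if
\[
|d_{klj}|,\ |\tilde d_{klj}|\ge\gamma j^{-2}\qquad\text{for all }k,\ l\text{ and }0<|j|\le K .
\]

Suppose that $\kappa=\kappa(p)$, and that $c(p)-c^0(p)$ has Lipschitz constant at most $a_0/2$. Then both divisors are monotone in $p$, with slopes of modulus between $a_0|j|/4$ and $C|j|$. Only $O(|j|)$ values of $l$ can make them small. Hence, for $\gamma\le1$ and each $j\ne0$,
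\begin{equation}\label{3-2}
\big|\{p:\ \min(|d_{klj}|,|\tilde d_{klj}|)<\gamma j^{-2}\text{ for some }k,l\}\big|\le C\gamma j^{-2}.
\end{equation}
We may therefore fix $\gamma\le1/4$ so that the set
\[
I_\gamma=\{p\in I:\ (c^0(p),\kappa(p))\text{ satisfies }DC(4\gamma,\infty)\}
\]
has positive measure. Let $p_*\in I_\gamma$ be a nonresonant density point of $I_\gamma$. We take the state at $p_*$ as the reference $(z_*,c_*,\kappa_*)$ in Section 2, and take $\rho_0$ smaller than the width of analyticity of the family. Constants may depend on these choices.

Write $\mathcal L=\mathcal L_0+\mathcal R$, where $\mathcal L_0$ has symbol $i\tilde d_{klj}$. By \eqref{2-5}, $\mathcal R$ is an integral operator in $\sigma'$ whose kernel $R$ is $\partial_\sigma A$ plus a trigonometric polynomial. Its values have zero mean in $\sigma$, and
\begin{equation}\label{3-3}
\|\mathcal R\eta\|_\rho\le C\|R\|_{\rho,5}\sum_{l,j}|\hat\eta_{lj}|\,e^{\rho|l|}(1+|j|)^{-5}.
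\end{equation}
Let $X_\rho$ be the space of $n$-tuples with zero mean on $\T^2$ and finite norm $\|\cdot\|_\rho$. Let $\Pi_K$ be the projection on the modes $|j|\le K$. We define
\[
T=\mathcal L_0^{-1}\Pi_K,\qquad S:X_\rho\times\mathbb C^3\to X_\rho,\quad S(g,\lambda)=g+\mathcal RTg+\lambda\cdot Y .
\]

\begin{lemma}\label{lm3-2}
There are $b_1\in(0,b_0/4)$, $K_*$ and $C$ with the following property. If $\rho\le\rho_0$, $(v,\kappa,\ep)\in\mathcal B_\rho(b_1)$, $K\ge K_*$ and $DC(\gamma,K)$ holds, then $S$ has a right inverse of norm at most $C$. It depends holomorphically on the data and is real for real data.
\end{lemma}

\begin{proof}
First consider the operator $S_*$ at the reference state, with $\ep=0$ and $K=\infty$. Here $\mathcal R_*T_*$ preserves the time frequency $l$. The function $Y_3=\partial_\sigma H(z_*)$ has frequency $0$, while $Y_1,Y_2$ have the same span as $e^{i\phi}\zeta'$ and $e^{-i\phi}\bar\zeta'$.

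We solve $S_*(g,\lambda)=f$ one frequency at a time, in the norm $\|\cdot\|_0$. By \eqref{3-3}, the norm of $\mathcal R_*T_*$ at frequency $l\ne0$ is at most
\[
C\sup_{k,j}\,(1+|j|)^{-5}|\tilde d_{klj}|^{-1}\le C/|l| .
\]
Indeed, either $|\tilde d_{klj}|\ge|l|/2$, or $|j|\ge|l|/C$ and the Diophantine bound applies. A Neumann series therefore handles all large $|l|$.

At each remaining frequency, $\mathcal L_0$ is an isomorphism from $\|\cdot\|_{0,1}$ to $\|\cdot\|_0$ (on functions of zero mean if $l=0$). So $1+\mathcal R_*T_*$ has the same range as $il+\partial_\sigma(c_*+\mathcal G)$. If $l\ne0$, the $\sigma$-mean is solved for by dividing by $il$. This leaves the operator $M+il$ on functions of zero mean. By \eqref{2-12} it is onto for $|l|\ge2$, and its range has codimension one for $l=0,1,-1$. By \eqref{2-13}, these three ranges are complemented by $Y_3$, $\zeta'$ and $\bar\zeta'$.

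We obtain a right inverse of $S_*$ which is bounded uniformly in $l$. At frequency $l$, the difference $g-f=-\mathcal R_*T_*g-\lambda\cdot Y$ has $\rho_0$-norm in $\sigma$ at most $C\|f_l\|_0$, by \eqref{3-3}. Hence the same right inverse $S_*^{-1}$ is bounded on $X_\rho$, uniformly for $\rho\le\rho_0$. Averaging it with its complex conjugate makes it real.

For general data and $0<|j|\le K$ we have
\[
|\tilde d_{klj}^{-1}-\tilde d_{*,klj}^{-1}|\le C|j|^5\big(|c-c_*|+|\kappa-\kappa_*|\big).
\]
Lemma \ref{lm2-1} and \eqref{3-3} now give $\|S-S_*\|\le C(b_1+K^{-1})$. For small $b_1$ and large $K_*$, the required right inverse is $S_*^{-1}(SS_*^{-1})^{-1}$.
\end{proof}

\begin{lemma}\label{lm3-3}
Under the hypotheses of Lemma \ref{lm3-2}, let $\|F(v)\|_\rho\le\alpha$ and $0<t<\rho$. There is an increment $\hat v=(h,\hat c,\lambda)$, holomorphic in the data and real for real data, such that
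\[
\|h\|_{\rho-t,7}+|\hat c|+|\lambda|\le Ct^{-18}\alpha .
\]
If the right side is at most $b_1$, then $\|F(v+\hat v)\|_{\rho-t}\le Ct^{-36}\alpha\,(\alpha+e^{-Kt/2})$.
\end{lemma}

\begin{proof}
By Lemmas \ref{lm2-2} and \ref{lm3-2} we can solve $S(g,\lambda)=-F\wedge z_\sigma$ with $\|g\|_\rho+|\lambda|\le C\alpha$. Put
\[
h_1=(Tg)\bn,\qquad G=F+DF(h_1,0,\lambda),\qquad \beta=\bn\wedge G .
\]
Since $T$ loses two derivatives, $\|h_1\|_{\rho-t/2,7}+\|\beta\|_{\rho-t/2}\le Ct^{-9}\alpha$. We have $G=(G\wedge z_\sigma)\bn+\beta z_\sigma$, and \eqref{2-7} gives $G\wedge z_\sigma=F_\sigma\wedge h_1-(1-\Pi_K)g$.

Next solve $\mathcal D\xi+\hat c=-\Pi_K\beta$ with $\xi$ of zero mean. Then $\|\xi\|_{\rho-t,7}+|\hat c|\le Ct^{-18}\alpha$. The same bound holds for $\xi z_\sigma$, by the product estimate in $\|\cdot\|_{\rho-3t/4}$ followed by the loss of $t/4$. Set $h=h_1+\xi z_\sigma$. By \eqref{2-8},
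\[
F+DF\,\hat v=\big(F_\sigma\wedge h_1-(1-\Pi_K)g\big)\bn+\big((1-\Pi_K)\beta\big)z_\sigma+\xi F_\sigma .
\]
The terms containing $F_\sigma$ are bounded by $Ct^{-19}\alpha^2$, and the truncation errors by $Ct^{-9}e^{-Kt/2}\alpha$. By Lemma \ref{lm2-1}, the Taylor remainder is at most $Ct^{-36}\alpha^2$.
\end{proof}

Fix a closed interval $I_*\subset I$ centred at $p_*$, and $r_{-1}>0$. We take both so small that, for small $\ep$, the data
\[
v_0(p)=\big(z^0(p),c^0(p),(\ep w_*\Gamma(p),0,0)\big),\quad\kappa(p),\quad\ep
\]
lie in $\mathcal B_{\rho_0}(b_1/2)$ for $p$ in the complex $r_{-1}$-neighbourhood of $I_*$. We also require that the last integral in \eqref{2-13} does not vanish on $I_*$.

\begin{lemma}\label{lm3-4}
For small $\ep$ and all $p$ in a subset of $I_*$ of positive measure, equation \eqref{2-3} has a real solution satisfying \eqref{3-1} with $\rho=\rho_0/2$.
\end{lemma}

\begin{proof}
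By the first identity in \eqref{2-2}, $\|F(v_0)\|_{\rho_0}\le\alpha_0:=C\ep^2$. For $q\ge0$ set
\begin{gather*}
t_q=2^{-q-2}\rho_0,\qquad\rho_{q+1}=\rho_q-t_q,\qquad\alpha_q=\alpha_0^{(3/2)^q},\\
K_q=8\cdot4^q\rho_0^{-1}|\log\alpha_0|,\qquad r_q=K_q^{-4}.
\end{gather*}
Then $e^{-K_qt_q/2}\le\alpha_q$. Let $\Delta_q=Ct_q^{-18}\alpha_q$ be the bound on the increment in Lemma \ref{lm3-3}. For small $\ep$ and all $q$,
\begin{equation}\label{3-4}
2Ct_q^{-36}\alpha_q^2\le\alpha_{q+1},\qquad \sum_{q'\ge q}\Delta_{q'}\le\min\big(C'\ep^2,\gamma K_q^{-3}\big),\qquad \sum_{q'\ge0}\frac{\Delta_{q'}}{r_{q'}}\le\ep .
\end{equation}

Put $\mathcal P_{-1}=I_*$. Suppose that $v_q$ is holomorphic on the $r_{q-1}$-neighbourhood of a closed set $\mathcal P_{q-1}\subset I_*$, is real for real $p$, and satisfies $\|F(v_q)\|_{\rho_q}\le\alpha_q$. Suppose also that the earlier increments are bounded by $\Delta_0,\dots,\Delta_{q-1}$. Define
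\[
\mathcal P_q=\{p\in\mathcal P_{q-1}:\ (c^{(q)}(p),\kappa(p))\text{ satisfies }DC(2\gamma,K_q)\},
\]
where $c^{(q)}$ is the $c$-component of $v_q$.

A holomorphic function bounded by $\Delta$ on the $r$-neighbourhood of a set is $8\Delta/r$-Lipschitz on its $r/2$-neighbourhood. By \eqref{3-4}, $c^{(q)}$ is therefore uniformly Lipschitz on the $r_q$-neighbourhood of $\mathcal P_q$. Since $CK_qr_q\le\gamma K_q^{-2}$, the condition $DC(\gamma,K_q)$ holds throughout this neighbourhood. There Lemma \ref{lm3-3} defines $v_{q+1}$, and \eqref{3-4} closes the induction. On $\mathcal P=\bigcap_q\mathcal P_q$ the sequence converges to a solution satisfying \eqref{3-1}.

It remains to estimate $|\mathcal P|$. Extend each $c^{(q+1)}-c^{(q)}$ from $\mathcal P_q$ to $I_*$ without increasing its supremum or its Lipschitz constant, taking zero if $\mathcal P_q$ is empty. Let $\tilde c$ be $c^0$ plus the sum of these extensions. Then $\tilde c-c^0$ is $8\ep$-Lipschitz, and $|\tilde c-c^{(q)}|\le\gamma K_q^{-3}$ on $\mathcal P_{q-1}$. By induction on $q$, we have $p\in\mathcal P$ whenever $(\tilde c(p),\kappa(p))$ satisfies $DC(3\gamma,\infty)$. For $p\in I_\gamma\cap I_*$, the conditions with $|j|\le K_0$ hold automatically. Applying \eqref{3-2} to the others gives
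\[
|\mathcal P|\ge|I_\gamma\cap I_*|-C/K_0 ,
\]
which is positive for small $\ep$.
\end{proof}

\begin{lemma}\label{lm3-5}
For small $\ep$, the solutions of Lemma \ref{lm3-4} satisfy $\mu_2=\mu_3=0$.
\end{lemma}

\begin{proof}
The vorticity $\vartheta$ is $2\pi$-periodic and is transported by the field \eqref{2-4}. Consider
\[
\mathcal I=\int P\vartheta,\qquad \mathcal E=\frac12\iint\Big(\frac1{2\pi}\log|y-y'|+E(\ep y,\ep y')\Big)\vartheta(y)\vartheta(y')-\mu_1\mathcal I .
\]
Both functionals are periodic. Differentiating them and using \eqref{2-2}, we obtain
\[
\int_0^{2\pi}\!\!\int\nabla P\cdot J\nabla\widetilde H\,\vartheta\,dy\,d\tau=0,\qquad
\int_0^{2\pi}\!\!\int\nabla\Phi\cdot J\nabla\widetilde H\,\vartheta\,dy\,d\tau=0 .
\]
We regard this as a homogeneous linear system for $(\mu_2,\mu_3)$. As $\ep\to0$, its coefficients approach, uniformly in $p$, their values for $\vartheta=\theta^0\circ Q_{-\tau}$, $P=y_1$ and $\nabla\Phi=\nabla\psi_\vartheta$, where $\theta^0=\theta_{z^0(p)}$.

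The first limiting row is $(-2\pi\Gamma(p),0)$, because $Q_\tau$ has zero mean. The function $\psi_{\theta^0}-|x|^2/2$ is constant on each contour. Hence the coefficient of $\mu_3$ in the second limiting row is
\[
2\pi\int\nabla\psi_{\theta^0}\cdot J\nabla H\,\theta^0=2\pi\int x\cdot J\nabla H\,\theta^0\ne0 .
\]
The system is therefore invertible for small $\ep$.
\end{proof}

Lemmas \ref{lm3-4} and \ref{lm3-5} prove Proposition \ref{prop}.

\section{Existence of co-rotating solutions: general cores}

\subsection{Removing resonances by a halo}

\begin{lemma}\label{lm4-1}
Let $(z_*,c_*,\kappa,\omega_0)$ be a nondegenerate rotating state, with operator $M_*$.

\emph{(i)} It belongs to an analytic family of rotating states with the same $\kappa$, parameterized by $\omega$ near $\omega_0$.

\emph{(ii)} Suppose that $2\omega_0j+\delta_*\ne0$ for all $j\ge1$, and let $w^0(\sigma)=Q_\sigma\be_1$. There are functions $z,c,\tilde w,\tilde c$, analytic in $(\delta,r)$ near $(\delta_*,0)$, with $(z,c,\tilde w)=(z_*,c_*,0)$ at $r=0$, and with the following property. For $r\ne0$, the curves $z_k$ together with the outer curve given by
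\[
z_0=r^{-1}w,\qquad w=w^0+r^2\tilde w,\qquad\kappa_0=\delta,\qquad c_0=-\omega_0+r^2\tilde c,
\]
solve \eqref{2-10} with $\omega=\omega_0+\delta/2$. The associated operator $M(\delta,r)$ extends analytically to $r=0$, and
\begin{equation}\label{4-1}
M(\delta,0)=M_*\oplus\operatorname{diag}_{j\ne0}\Big(-i\omega_0j-\frac{i\delta}2\sgn j\Big).
\end{equation}
\end{lemma}

\begin{proof}
(i) With additional unknowns $\mu\in\mathbb R$ and $\nu\in\mathbb R^n$, consider
\begin{equation}\label{4-2}
c_kz_k'-J\nabla\big(\psi_{\theta_z}-\tfrac\omega2|x|^2+\mu H\big)(z_k)+\nu_k\bn_{*,k}=0 .
\end{equation}
The left side is analytic from $\|\cdot\|_{\rho,1}$ to $\|\cdot\|_\rho$ for small $\rho>0$. By \eqref{2-7}, the normal component of its derivative is $M_*\eta+\mu\,\partial_\sigma H(z_*)+\nu$ when $\eta$ has zero mean. This is onto by \eqref{2-13}. By \eqref{2-8}, any tangential component can then be produced by $c_*\xi'+\hat c$. So the derivative is onto, and its kernel is finite dimensional. The analytic implicit function theorem applies on a complement of the kernel.

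Take the wedge product of \eqref{4-2} with $z_k'$ and integrate. This gives $\nu_k=0$. Now pair the wedge product with $|z|^2$, and use \eqref{2-13} and $\int Jx\cdot\nabla\psi_\theta\,\theta=0$. This gives $\mu=0$.

(ii) Let $\mathbf u_w$ be the velocity of the unit patch bounded by $w$, so that $\mathbf u_{w^0}(x)=Jx/2$ in the unit disk. The equations for the inner curves are \eqref{4-2} with $\omega_0$ in place of $\omega$, and with the extra term
\[
-\delta r^{-1}(\mathbf u_w-\mathbf u_{w^0})(rz_k).
\]
This term is analytic and vanishes at $r=0$. We divide the equation for the outer curve by $r$ and add one unknown $\nu_0$:
\[
r^{-2}\big[-\omega_0w'+\omega Jw-\delta\mathbf u_w(w)\big]+\tilde c\,w'-\frac1{2\pi}\int\frac{J(w-ry)}{|w-ry|^2}\theta_z(y)\,dy+\nu_0w^0=0 .
\]
Here $\theta_z$ involves only the inner curves. The bracket vanishes at $w=w^0$, so this equation is also analytic up to $r=0$.

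At $r=0$ the system is solved, for every $\delta$, by $z_*$, $c_*$, $\tilde w=0$ and $\tilde c=\frac1{2\pi}\int\theta_{z_*}$. Its derivative there is block triangular. The normal part of the outer block is $\nu_0$ plus the multiplier in \eqref{4-1}, and this is onto at $\delta=\delta_*$. We conclude as in (i). For $r\ne0$, the same two identities, taken over all the curves, show that the added unknowns vanish.

Finally, the kernels coupling $z_0$ to $z_k$ in $M$ are multiples of $\partial_\sigma\log|w-rz_k|$. They are analytic and vanish at $r=0$. The outer diagonal block depends only on $\delta$, $c_0$ and $w$. This proves \eqref{4-1}.
\end{proof}

We shall use a standard consequence of Lyapunov--Schmidt reduction. For an analytic family of Fredholm operators over a connected parameter domain, the set where the dimension of the kernel exceeds a given number is an analytic set. If it is not the whole domain, it has measure zero, and it is discrete when there is one parameter.

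\begin{lemma}\label{lm4-2}
Let $D$ be a nondegenerate V-state, and apply Lemma \ref{lm4-1}(ii) with $\delta_*=0$. For almost every small $r>0$, the normalized states with $p=\delta\in[r^3,2r^3]$ form an admissible family.
\end{lemma}

\begin{proof}
The spectrum of $M_*$ is countable. So there are arbitrarily small $\delta$ for which $\delta/\omega_0$ is irrational and $M_*+il(\omega_0+\delta/2)$ is injective for every $l\ne0$. For such $\delta$, the outer block of $M(\delta,0)+il\omega$ has symbol
\[
i\omega_0(l-j)+\frac{i\delta}2(l-\sgn j).
\]
It vanishes only for $l=j=\pm1$. Thus \eqref{2-12} holds at $(\delta,0)$.

By analyticity and \eqref{2-11}, condition \eqref{2-12} holds for almost every $(\delta,r)$ near the origin. By Fubini's theorem, for almost every $r$ it holds for almost every $\delta$. Finally, at $r=0$ none of $c_0,\dots,c_n$ depends on $\delta$. Hence $\partial_\delta(c_k/\omega)=-c_k/(2\omega_0^2)\ne0$ at the origin, and these derivatives remain nonzero nearby.
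\end{proof}

\subsection{Ellipses and the global curves}

We recall what we need from \cite[Theorem 1.1 and Sections 2--4]{HMW}, which rests on \cite{BT}. The continuous curve $\mathscr C_m$ consists of pairs $(Z,\omega)\in C^{3+\alpha}\times\mathbb R$. Here
\[
Z(w)=w+\sum_{n\ge1}a_nw^{-n}
\]
is the exterior conformal map of a V-state. The $a_n$ are real, and vanish unless $m$ divides $n+1$. Each boundary is analytic and has no stagnation point. Near each of its points the curve has a real analytic reparameterization. It starts from the disk, with $\omega=(m-1)/(2m)$, as an analytic arc in $s=a_{m-1}$.

Write $w=e^{ix}$ and
\[
L(w,v)=\log\frac{Z(w)-Z(v)}{w-v}=-\sum_{n,j\ge1}b_{nj}w^{-j}v^{-n}.
\]
Then $\sum_jb_{1j}w^{-j}=Z(w)-w$. Inserting $\log|Z(w)-Z(v)|=\log|w-v|+\operatorname{Re}L$ in \eqref{2-6}, we find that the velocity on the boundary is $\frac i2(w-\sum_{n,j}na_nb_{nj}w^j)$. In the rotating frame a boundary particle obeys $\dot x=V(x)$, where the \emph{real} function $V$ satisfies
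\begin{equation}\label{4-3}
2VZ'(w)=1-\sum_{n,j}na_nb_{nj}w^{j-1}-2\omega\frac{Z(w)}w .
\end{equation}
Changing variables from $\sigma$ to $x$, with $\eta$ transforming as a density, gives $c^{-1}=\frac1{2\pi}\int_\T V^{-1}dx$ and
\begin{equation}\label{4-4}
M\eta=\partial_x\Big(V\eta-\frac12|\partial_x|^{-1}\eta+\frac1{2\pi}\int_\T\operatorname{Re}L(e^{ix},e^{ix'})\eta(x')\,dx'\Big).
\end{equation}
Both $c$ and the operator $M:H^1\to L^2$ depend analytically on $(Z,\omega)$.

\begin{lemma}\label{lm4-3}
All but countably many Kirchhoff ellipses $Z=w+s/w$, $0<s<1$, are nondegenerate.
\end{lemma}

\begin{proof}
This is Love's calculation \cite{Love}. Here $b_{nn}=s^n/n$, the other $b_{nj}$ vanish, and $V=\omega=(1-s^2)/4$. By \eqref{4-4}, the kernel of $M$ is spanned by the functions $\cos nx$ with $n(1-s^2)=2(1+s^n)$ and the functions $\sin nx$ with $n(1-s^2)=2(1-s^n)$. Only the equation for $\sin2x$ holds identically in $s$.
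\end{proof}

\begin{lemma}\label{lm4-4}
Let $m\ge3$. After normalization, all but countably many points of $\mathscr C_m$ lie in the interior of an admissible family of states with a single contour.
\end{lemma}

\begin{proof}
\emph{Step 1: expansion at the disk.} We have $b_{m-1,1}=s$, and $a_n=O(s^2)$ for $n>m-1$. So the sum in \eqref{4-3} is $(m-1)s^2+O(s^3)$. Up to $O(s^3)$, the real function $V$ therefore extends holomorphically to $|w|>1$, and is constant. The coefficient of $w^{-n-1}$ in \eqref{4-3} gives $(nV-\omega)a_n=O(s^3)$. At $s=0$ we have $V=1/(2m)$, so $nV\ne\omega$ for $n>m-1$. Hence $Z=w+sw^{1-m}+O(s^3)$.

Expanding the logarithm, we find that up to an error $O(s^3)$ in $L$,
\begin{equation}\label{4-5}
b_{nj}=s\quad(n+j=m),\qquad b_{nj}=\frac{s^2}2\big(\min(n,j)-1\big)\quad(n+j=2m),
\end{equation}
and the other coefficients vanish. The sum in \eqref{4-3} is thus
\[
(m-1)s^2+\tfrac12(m-1)(m-2)s^3w^m+O(s^4).
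\]
Let $V_0$ be the mean of $V$. Let $V_1$ be its coefficient of $w^m$, which equals its coefficient of $w^{-m}$. Comparing the coefficients of $1$, $w^m$ and $w^{-m}$ in \eqref{4-3} gives, up to $O(s^4)$,
\begin{gather*}
2V_0=1-(m-1)s^2-2\omega,\qquad 2V_1=-\tfrac12(m-1)(m-2)s^3,\\
V_1-(m-1)sV_0=-\omega s .
\end{gather*}
It follows that $V=c+O(s^3)$ and
\begin{equation}\label{4-6}
\omega=\frac{m-1}{2m}-\frac{m-1}4s^2+O(s^3),\qquad c=\frac1{2m}-\frac{m-1}4s^2+O(s^3).
\end{equation}
Since $m\ge3$, neither $\omega$ nor $c/\omega$ is constant.

\emph{Step 2: the spectrum near the disk.} We show that, for each fixed $l$, \eqref{2-12} holds for small $s>0$. By conjugation it suffices to consider $M-il\omega$ with $l\ge0$. At $s=0$,
\[
Me^{ijx}=i\sgn(j)\frac{|j|-m}{2m}e^{ijx}.
\]
The eigenvalue $il\omega$ is double for $l=0$, with $j=\pm m$. It is double for $l=1$, with $j=-1$ and $j=2m-1$. It is simple for $l\ge2$, with $j=m+l(m-1)$. So it suffices to show that $M-il\omega$ does not vanish on the corresponding perturbed spectral subspace.

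For $l=0$, dilate the patches to a fixed area and differentiate the V-state equation in $s$. We obtain $\eta$ of zero mean with $M\eta=\frac12\frac{d\omega}{ds}(|z|^2)'\ne0$. Since $M^2\eta=0$, this $\eta$ lies in the spectral subspace.

For $l\ge1$, take $j=m+l(m-1)\ge2m-1$. By \eqref{4-5}, the integral in \eqref{4-4} is $O(s^3)$ for $\eta=e^{ijx}$; note that the value of $b_{2m-1,1}$ in \eqref{4-5} is zero. Hence, by \eqref{4-6},
\[
(M-il\omega)e^{ijx}=i\big(cj-\tfrac12-l\omega\big)e^{ijx}+O(s^3)=-i\frac{m-1}4(j-l)s^2e^{ijx}+O(s^3).
\]
Here $j-l=m+l(m-2)>0$. The spectral projection commutes with $M$ and maps $e^{ijx}$ to $e^{ijx}+O(s)$. Applying it gives the claim.

\emph{Step 3: continuation.} Fix $l$. In each local analytic parameterization of $\mathscr C_m$, condition \eqref{2-12} fails either everywhere or on a discrete set. Step 2 and connectedness exclude the first alternative. Likewise, $\omega$ and $c/\omega$ are nowhere locally constant. So at all but countably many points the state is nonresonant, $\omega$ is a local coordinate on $\mathscr C_m$, and $d(c/\omega)/d\omega\ne0$.

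At such a point take the family of Lemma \ref{lm4-1}(i). It contains a nonresonant state, so almost all its members are nonresonant. Its derivative in $\omega$ and that of $\mathscr C_m$ differ by a solution of the homogeneous linearization of \eqref{2-10}. By nondegeneracy and \eqref{2-8}, this difference is a combination of a dilation, a rotation and a shift of $\sigma$. None of these changes $c$. Thus $d(c/\omega)/d\omega\ne0$ for this family too, and it is admissible on a small interval.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm1}.}
If $\vartheta$ solves \eqref{2-1}, then so does $\omega\vartheta(\cdot,\omega\tau)$, with $\omega\mu_1$ in place of $\mu_1$. This undoes the normalization.

Let $D$ be nondegenerate. Fix $r$ as in Lemma \ref{lm4-2} and apply Proposition \ref{prop}. For every $\ep<\ep_0(r)$ we obtain a solution \eqref{1-2}--\eqref{1-3} with $\delta_\ep\in[r^3,2r^3]$ and $\omega_\ep=\omega_0+\delta_\ep/2$. Up to errors at most $C_r\ep$, the following hold:
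\begin{itemize}
\item the curves $Q_{-\omega_\ep\tau}\partial D_\ep(\tau)$ are $O(r)$-close to $\partial D$ in $C^2$;
\item $\operatorname{diam}B_\ep=O(1/r)$ and $\delta_\ep|B_\ep|=O(r)$;
\item $\Omega_\ep=w_*|D|+O(r)$.
\end{itemize}
Letting $r=r(\ep)$ tend to zero slowly enough, along a sequence of such values, proves the assertion.

By a diagonal argument, the conclusion passes to $C^2$-limits of nondegenerate V-states with convergent angular velocities. By Lemmas \ref{lm4-3} and \ref{lm4-4}, these limits include all ellipses and all non-circular patches on $\mathscr C_m$. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{thm2}.}
By Lemma \ref{lm4-4}, there is a sequence of admissible one-contour families which, before normalization, shrink to $D$. Apply Proposition \ref{prop} to each of them, undo the normalization, and pass along the sequence slowly as $\ep\to0$. \qed

\begin{remark}\label{rem-holes}
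Let $D$ be a nondegenerate V-state whose angular velocity is not of the form $1/(2j)$, $j\ge1$. Apply Lemma \ref{lm4-1}(ii) to $-\chi_D$ with $\delta=\delta_*=1$. For small $r$ we obtain a V-state which is a large, nearly circular domain with a perturbation of $D$ removed. It is nondegenerate by \eqref{4-1}. Taking $D$ to be a generic ellipse, we see that Theorem \ref{thm1} applies to doubly connected cores with a non-circular hole. V-states whose holes come from small co-rotating patches were constructed in \cite{BCG,XZ}.
\end{remark}

\section{Existence of travelling solutions}

Inserting \eqref{1-6} into \eqref{1-1} leads again to \eqref{2-1}, now with
\[
\mu_1=\ep W_\ep,\qquad P(y)=y_1,\qquad E(a,b)=-\frac1{2\pi}\log\big|\be_1+a-(\be_1+b)^*\big| .
\]

\noindent\textbf{Proof of Theorem \ref{thm3}.}
Sections 2 and 3 use only the following facts about $E$ and $P$: the kernel $E$ is symmetric and analytic near $(0,0)$; the function $P$ is a polynomial in $(y,\ep)$ which equals $y_1$ at $\ep=0$; and \eqref{2-2} holds.

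The first two facts are clear here. Direct differentiation gives $\nabla_aE(0,0)=-\be_1/(4\pi)$. The flow of $J\nabla P=\be_2$ is a vertical translation, and it preserves the kernel $\frac1{2\pi}\log|y-y'|+E(\ep y,\ep y')$. So \eqref{2-2} holds with $w_*=-1/(4\pi)$, and Proposition \ref{prop} applies.

The admissible families of Section 4 do not involve $E$ or $P$. The proofs of Theorems \ref{thm1} and \ref{thm2} therefore give the required solutions, with $W_\ep\to w_*|D|$. \qed

\end{document}
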